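\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, tikz-cd, hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{notation}[definition]{Notation}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
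\newcommand{\KK}{\mathbf{K}}
\newcommand{\Kb}{\mathcal{K}^b}
\newcommand{\sh}{\mathcal{H}^{\mathrm{st}}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\eff}{\operatorname{eff}}
\newcommand{\Ac}{\operatorname{Ac}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\ho}{\operatorname{Ho}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}

\title{The $K$-theory spectrum of a triangulated category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We attach a connective spectrum $\mathbf{K}(\mathcal{T})$ to every small triangulated category $\mathcal{T}$, functorially in all triangle functors and without reference to a model. Its group of components is the Grothendieck group of $\mathcal{T}$. For every bounded t-structure on $\mathcal{T}$, it is equivalent to the Quillen $K$-theory of the heart. This solves Neeman's problem of finding a functorial $K$-theory of triangulated categories which satisfies the theorem of the heart. In particular, any two bounded t-structures on an arbitrary triangulated category have hearts with the same $K$-theory.
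\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A triangulated category with a bounded t-structure has the same Grothendieck group as its heart. In the presence of a model, Neeman extended this to the higher $K$-groups \cite{Nee98}. His \emph{theorem of the heart} is now mostly used in the following form, due to Barwick.

\begin{theorem*}[\cite{Bar15}]
Let $\cC$ be a small stable $\infty$-category with a bounded t-structure. Then $K(\cC^\heartsuit)\to K(\cC)$ is an equivalence of connective spectra.
\end{theorem*}

Neeman's aim was a theory which uses only the triangulated category $\cT$. His survey \cite{Nee05} discusses three candidates. The space $K({}^w\cT)$ is built from diagrams which lift to a Waldhausen model. It satisfies the theorem of the heart if $\cT$ has a model, but it is not known to be a functor of $\cT$. The spaces $K({}^d\cT)$ and $K({}^v\cT)$ are functors, but the $K$-theory of a heart is only known to be a retract of them. The survey leaves open whether some construction has both properties; see also the introduction of \cite{Mal07}.

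We give such a construction. Write $\cT^\oplus$ for $\cT$ with the split exact structure. Let $\Delta(\cT)$ be the exact category obtained by closing the distinguished triangles $X\to Y\to Z\to\Sigma X$ under termwise split extensions. Evaluating a triangle at its three terms, we set
\[
\KK(\cT)=\cofib\bigl(K(\Delta(\cT))\longrightarrow K(\cT^\oplus)^3\bigr).
\]
The following theorem is proved in Section~\ref{sec:properties}.

\begin{theorem}\label{thm:main}
The construction $\KK$ is a functor from the $(2,1)$-category of small triangulated categories and triangle functors to connective spectra. Moreover,
\begin{enumerate}
\item\label{item:zero} $\pi_0\KK(\cT)$ is naturally isomorphic to $K_0(\cT)$,
\item\label{item:heart} for every bounded t-structure on $\cT$, the inclusion of the heart $\cA$ induces an equivalence $K(\cA)\simeq\KK(\cT)$, and
\item\label{item:models} there is a natural map $K(\cC)\to\KK(\ho(\cC))$ for small stable $\infty$-categories $\cC$, which is an equivalence whenever $\cC$ admits a bounded t-structure.
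\end{enumerate}
\end{theorem}

Without a model, a theorem of the heart was previously available for $K_0$ and $K_1$, through the determinant functors of Breuning \cite{Bre11} and of Muro, Tonks and Witte \cite{MTW15}. We do not decide whether $K({}^d\cT)$ or $K({}^v\cT)$ satisfies \eqref{item:heart}. Nor do we claim a general localization theorem: by Schlichting \cite{Sch02}, no functor on triangulated categories both satisfies localization and recovers the $K$-theory of all exact categories.

The idea comes from Klemenc's construction of the stable hull of an exact $\infty$-category $\cE$ \cite{Kle22}. He presents it as the hull of $\cE^\oplus$ modulo acyclic objects, and shows that the acyclic objects are built from an abelian category, the effaceable functors on $\ho(\cE)$. Thus $K(\cE)$ is the split $K$-theory of $\cE$ modulo the $K$-theory of an abelian category which is visible in the homotopy category. The definition of $\KK(\cT)$ imitates this presentation. To compute it, we show that the effaceable functors on $\cT_{\geq0}$ which vanish on $\cT_{\geq1}$ generate the heart of a bounded t-structure on the stable category of $\Delta(\cT)$. That category has a model whether or not $\cT$ does, so Barwick's theorem applies to it.

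The t-structure on acyclic objects has been used to produce examples in negative $K$-theory by Neeman \cite{Nee21} and by Ramzi, Sosnilo and Winges \cite{RSW}. Enlarging the class of triangles to make it closed under mapping cones is the idea behind Vaknin's virtual triangles \cite{Vak01}. Our t-structure is in the spirit of Orlov's truncation argument for graded singularity categories \cite{Orl09} and, for hereditary algebras, of a theorem of Iyama and Oppermann \cite{IO13}.

Theorem~\ref{thm:main} has two immediate consequences which mention only Quillen's $K$-theory.

\begin{corollary*}
Let $\cA\subseteq\cT$ and $\cA'\subseteq\cT'$ be hearts of bounded t-structures on small triangulated categories.
\begin{enumerate}
\item If $\cT$ and $\cT'$ are triangle equivalent, then $K(\cA)\simeq K(\cA')$.
\item Every triangle functor $\cT\to\cT'$ induces a map $K(\cA)\to K(\cA')$, compatibly with composition. It is the usual map if the functor is t-exact or comes from an exact functor of stable $\infty$-categories.
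\end{enumerate}
\end{corollary*}

For instance, the $G$-theory of noetherian schemes is functorial in all triangle functors between bounded derived categories of coherent sheaves, including those which are not of Fourier--Mukai type \cite{RVN19}.

\section{Preliminaries}
All categories to which we apply $K$-theory are essentially small, $K$ denotes the connective spectrum, and t-structures are indexed homologically.

\subsection{Effaceable functors and the stable hull}
For an additive category $\cX$, we write $\md(\cX)$ for the category of finitely presented additive functors $\cX^{op}\to\mathbf{Ab}$, and $\ol X$ for the functor represented by $X$. If $\cX$ has weak kernels, then $\md(\cX)$ is abelian. In this case, an additive functor from $\cX$ to an abelian category extends to an exact functor on $\md(\cX)$ provided that it sends a weak kernel sequence of each morphism to an exact sequence. If $\cX$ is triangulated, the representable functors are injective as well as projective in $\md(\cX)$ \cite{Fre66}. We also use that an exact functor of abelian categories with a fully faithful adjoint is a Serre quotient.

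Let $\cE$ be an exact $\infty$-category with stable hull $\sh(\cE)$. We put $\Kb(\cE)=\sh(\cE^\oplus)$. If $\cE$ is an ordinary category, these are the bounded derived $\infty$-category $D^b(\cE)$ and the $\infty$-category of bounded complexes. A functor on $\ho(\cE)$ is \emph{effaceable} if it has the form $\coker(\ol Y\to\ol Z)$ for an exact sequence $X\to Y\to Z$. These functors span a category $\eff(\cE)$. The total cofibers of the exact sequences generate a stable subcategory $\Ac(\cE)\subseteq\Kb(\cE)$.

\begin{prop}[{\cite[Th.~1 and Sec.~2]{Kle22}}]\label{prop:klemenc}
The functor $\cE\to\sh(\cE)$ is the universal exact functor to a stable $\infty$-category. It is fully faithful, reflects exact sequences and has extension-closed image, and $\sh(\cE)=\Kb(\cE)/\Ac(\cE)$. The total cofiber of an exact sequence is the corresponding effaceable functor in degree zero, and $\eff(\cE)$ is closed under kernels, cokernels and extensions. Consequently $\Ac(\cE)$ has a bounded t-structure with heart $\eff(\cE)$.
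\end{prop}

\subsection{Algebraic $K$-theory}
Besides Barwick's theorem, we use the following results.
\begin{itemize}
\item \emph{Additivity} \cite{Qui73,Bar16}. $K$ is additive on exact sequences of exact functors and preserves finite products and filtered colimits. Hence, if a stable $\infty$-category $\cC$ is generated by stable subcategories $\cC_p$, $p\in\Z$, with $\Hom(\cC_q,\cC_p)=0$ for $q>p$, then $K(\cC)\simeq\bigoplus_pK(\cC_p)$.
\item \emph{The Gillet--Waldhausen theorem} \cite{SW25}. For every exact $\infty$-category $\cE$, we have $K(\cE)\simeq K(\sh(\cE))$.
\item \emph{Localization} \cite{Qui73,HLS}. The quotient of an abelian category by a Serre subcategory, or of a stable $\infty$-category by a thick subcategory, gives a cofiber sequence of $K$-theory spectra.
\item \emph{Resolution} \cite{Qui73,Sau}. An abelian category in which every object has a finite projective resolution has the same $K$-theory as its projectives. If $\cE'\subseteq\cE$ is a full subcategory of an exact $\infty$-category, closed under extensions and admissible quotients, and every object of $\cE$ has a cofibration into an object of $\cE'$, then $K(\cE')\simeq K(\cE)$.
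\item \emph{D\'evissage} \cite{Qui73}. Let $\cB'$ be a full additive subcategory of an abelian category $\cB$, closed under subobjects and quotients. If every object of $\cB$ is an iterated extension of objects of $\cB'$, then $K(\cB')\simeq K(\cB)$.
\end{itemize}
A triangulated category with a bounded t-structure is idempotent complete \cite{LC07}. In particular, $\Ac(\cE)$ is thick in $\Kb(\cE)$.

\section{The exact category of triangles}

\begin{definition}
A \emph{candidate triangle} in a triangulated category $\cT$ is a diagram
$X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}\Sigma X$
with $gf=0$, $hg=0$ and $\Sigma f\circ h=0$. Candidate triangles form an exact category, whose exact sequences are those which are split exact in each of the three terms. We let $\Delta(\cT)$ be its smallest full subcategory which contains the distinguished triangles and is closed under extensions. The three terms define exact functors $x,y,z\colon\Delta(\cT)\to\cT^\oplus$.
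\end{definition}

Throughout the rest of this section, $\cT$ carries a bounded t-structure with heart $\cA$. Replacing $\cT$ by an equivalent category, we assume that $\Sigma$ is an automorphism.

\begin{notation}
We regard a candidate triangle as a \emph{periodic complex}: a complex $C$ in $\cT$ with $C_{p-3}=\Sigma C_p$ and $d_{p-3}=\Sigma d_p$, where $(C_2,C_1,C_0)=(X,Y,Z)$. The shift $C[1]$ is a rotation of $C$. So $\Delta(\cT)$ is closed under $[\pm1]$, and hence under mapping cones. For $C\in\Delta(\cT)$, the complex $\ol C$ is acyclic. Therefore
\[
M\colon\Delta(\cT)\to\md(\cT),\qquad M(C)=\coker(\ol C_1\to\ol C_0),
\]
is an exact functor, and $\ol C$ is a complete projective resolution of $M(C)$.

For $U\in\cT$, let $D_p(U)$ be the periodic complex formed by $\id_U$ in degrees $p$ and $p-1$ and its translates. Then
\[
\Hom(D_pU,C)=\Hom(U,C_p),\qquad\Hom(C,D_pU)=\Hom(C_{p-1},U),
\]
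and $D_{p+3}U=D_p\Sigma U$. We write $\cP$ for the category of periodic complexes with a periodic contracting homotopy.
\end{notation}

As idempotents split in $\cT$, the objects of $\cP$ are the sums $D_0U\oplus D_1U'\oplus D_2U''$. They are distinguished, and they are projective and injective in $\Delta(\cT)$. The sequences $C\to\Cone(\id_C)\to C[1]$ show that $\Delta(\cT)$ is a Frobenius category with $\cP$ as its projectives. By \cite{KV87}, the homotopy category of
\[
\cS=D^b(\Delta(\cT))/\Kb(\cP)
\]
is $\Delta(\cT)$ modulo periodic homotopies. Since $\cP$ is idempotent complete, $\Kb(\cP)$ is thick, and we obtain a cofiber sequence
\begin{equation}\label{eq:frobenius}
K(\cP)\to K(\Delta(\cT))\to K(\cS).
\end{equation}

\subsection{Contractible triangles}
Let $\cN\subseteq\Kb(\cT)$ be the stable subcategory generated by the two-term complexes $\tau_{\geq1}U\to U$ with $U\in\cT_{\geq0}$. Here $\cT$ is treated as an additive category, and we apply $\Sigma$ and $D_p$ to complexes termwise. By adjunction,
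\begin{equation}\label{eq:orthogonal}
\Hom(W,N)\text{ is an acyclic complex for all }W\in\cT_{\geq1},\ N\in\cN.
\end{equation}

\begin{prop}\label{prop:contractible}
The following statements hold:
\begin{enumerate}
\item The functors $\Sigma^\ell$ induce equivalences $\bigoplus_{\ell\in\Z}K(\cN)\simeq K(\cT^\oplus)$ and $\bigoplus_{\ell\geq m}K(\cN)\simeq K(\cT_{\geq m}^\oplus)$.
\item The functors $D_0,D_1,D_2$ induce an equivalence $K(\cT^\oplus)^3\simeq K(\cP)$.
\end{enumerate}
\end{prop}
\begin{proof}
The tower $(\tau_{\geq\ell}U)_\ell$ of an object $U\in\cT_{\geq m}$ is finite. It exhibits $U$ in $\Kb(\cT)$ as an iterated extension of objects of the categories $\Sigma^\ell\cN$ with $\ell\geq m$. By \eqref{eq:orthogonal}, we have $\Hom(\Sigma^{\ell'}\cN,\Sigma^\ell\cN)=0$ for $\ell'>\ell$. Additivity gives (1).

The functors $D_p$ are fully faithful. Since $D_p\Sigma^\ell=D_{p+3\ell}$, the subcategories $D_p\cN$, $p\in\Z$, generate $\Kb(\cP)$. Let $q>p$ and $W\in\cT_{\geq0}$. As a functor of $U$, the group $\Hom(D_qW,D_pU)=\Hom(W,(D_pU)_q)$ is either zero or $\Hom(\Sigma^\ell W,U)$ for some $\ell\geq1$. So $\Hom(D_q\cN,D_p\cN)=0$ by \eqref{eq:orthogonal}. Thus $K(\cP)\simeq\bigoplus_pK(\cN)$, and (2) follows from (1) by sorting the indices modulo three.
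\end{proof}

\subsection{Comparison with Auslander's formula}
Auslander \cite{Aus66} showed that $\id_\cA$ extends to an exact functor $L_\cA\colon\md(\cA)\to\cA$ which identifies $\cA$ with $\md(\cA)/\eff(\cA)$. We need a second presentation of $\cA$.

Complete a morphism in $\cT_{\geq0}$ to a distinguished triangle $C$ in which it is $C_1\to C_0$. The complex $(\tau_{\geq0}C_p)_{p\geq0}$ is bounded, and the functors it represents on $\cT_{\geq0}$ resolve $\coker(\ol C_1\to\ol C_0)$. Hence $\md(\cT_{\geq0})$ is abelian and all its objects have finite projective resolutions. By resolution, we identify
\[
K(\md(\cT_{\geq0}))=K(\cT_{\geq0}^\oplus),
\]
and likewise for $\cT_{\geq1}$ and for $\cA$. The functor $\pi_0\colon\cT_{\geq0}\to\cA$ sends the weak kernel sequence $\tau_{\geq0}C_2\to C_1\to C_0$ to an exact sequence. So it extends to an exact functor $L\colon\md(\cT_{\geq0})\to\cA$.

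\begin{definition}
Let $\cV\subseteq\md(\cT_{\geq0})$ be the Serre subcategory of functors which vanish on $\cT_{\geq1}$, and let $j\colon\cF\hookrightarrow\cV$ be the kernel of $L|_\cV$.
\end{definition}

The right adjoint $A\mapsto\ol A$ of $L$ is fully faithful and takes values in $\cV$, so $\cV/\cF\simeq\cA$. Precomposition with $\pi_0$ is an exact functor $\pi_0^*\colon\md(\cA)\to\cV$ which preserves representable functors. It satisfies $L\pi_0^*\cong L_\cA$ and thus sends $\eff(\cA)$ to $\cF$.

\begin{prop}\label{prop:auslander}
For every $n$, the vertical maps in the square
\[
\begin{tikzcd}
K_n(\eff(\cA))\ar[r]\ar[d,"\pi_0^*"]&K_n(\md(\cA))\ar[d,"\pi_0^*"]\\
K_n(\cF)\ar[r,"j"]&K_n(\cV)
\end{tikzcd}
\]
are injective, and $j$ induces an isomorphism between their cokernels.
\end{prop}
\begin{proof}
By localization, both rows of the corresponding square of spectra have cofiber $K(\cA)$, so that square is cartesian. It therefore suffices to prove injectivity. The composite
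\[
r\colon K_*(\cV)\to K_*(\md(\cT_{\geq0}))=K_*(\cT_{\geq0}^\oplus)\xrightarrow{\pi_0}K_*(\cA^\oplus)=K_*(\md(\cA))
\]
satisfies $r\pi_0^*=\id$ and $L_\cA r=L$. The first equation shows that the right map is injective. An element in the kernel of the left map is then the boundary of some $a\in K_{n+1}(\cA)$ whose boundary in $K_n(\cF)$ vanishes. So $a$ lifts to $K_{n+1}(\cV)$. By the second equation it lifts to $K_{n+1}(\md(\cA))$, and its boundary in $K_n(\eff(\cA))$ is zero.
\end{proof}

For $U\in\cT$, define $v(U)\in\cV$ by the exact sequence of functors on $\cT_{\geq0}$
\begin{equation}\label{eq:v}
0\to\Hom(-,\tau_{\geq1}U)\to\Hom(-,U)\to v(U)\to0.
\end{equation}
The first map is injective because $\Hom(\cT_{\geq0},\Sigma^{-1}\tau_{\leq0}U)=0$. The functor $v\colon\cT\to\cV$ is additive, inverts $\tau_{\geq0}U\to U$, and vanishes on $\cT_{\geq1}$ and on $\cT_{\leq-1}$. Every class in $K_n(\cT^\oplus)$ comes from some $\cT_{\geq-m}\cap\cT_{\leq m}$, so the sum
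\[
e=\sum_{\ell\in\Z}(-1)^\ell\,v\Sigma^{-\ell}\colon K_n(\cT^\oplus)\to K_n(\cV)
\]
is finite on each class.

\begin{prop}\label{prop:euler}
For every $n$, the following sequence is exact:
\[
0\to K_n(\cT^\oplus)\xrightarrow{1+\Sigma^{-1}}K_n(\cT^\oplus)\xrightarrow{\ e\ }K_n(\cV)\to0.
\]
\end{prop}
\begin{proof}
Restriction $\md(\cT_{\geq0})\to\md(\cT_{\geq1})$ is exact, has kernel $\cV$ and has a fully faithful left adjoint. On representable functors it is $\tau_{\geq1}$. This gives a cofiber sequence
\[
K(\cV)\xrightarrow{\ i\ }K(\cT_{\geq0}^\oplus)\xrightarrow{\tau_{\geq1}}K(\cT_{\geq1}^\oplus).
\]
In the decomposition of Proposition~\ref{prop:contractible}, the second map is the projection away from the summand $\ell=0$. So $i$ identifies $K_n(\cV)$ with $K_n(\cN)$. By \eqref{eq:v} we have $iv=1-\tau_{\geq1}$ on $K_n(\cT_{\geq0}^\oplus)$. Hence $v\colon K_n(\cN)\to K_n(\cV)$ is an isomorphism. On the other hand, $v$ sends the generators of $\Sigma^\ell\cN$ to acyclic complexes for $\ell\neq0$. Thus $K_n(\cT^\oplus)\cong K_n(\cV)[\Sigma^{\pm1}]$, and $e$ is evaluation at $\Sigma=-1$.
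\end{proof}

\subsection{A t-structure on triangles}
Let $\cM\subseteq\md(\cT)$ consist of the functors $M(C)$, where $C$ is a distinguished triangle with $X,Y,Z\in\cT_{\geq0}$. Equivalently, these are the functors presented by a morphism $Y\to Z$ in $\cT_{\geq0}$ which is an epimorphism on $\pi_0$. The category $\cM$ contains $\ol Z$ for $Z\in\cT_{\geq1}$, and it is closed under kernels and cokernels by Proposition~\ref{prop:wide}.

Restriction $\cM\to\md(\cT_{\geq0})$ is exact. It is fully faithful, because morphisms from $M(C)$ to $N$ are given by $\ker(N(Z)\to N(Y))$ in both categories. Its essential image is the kernel of $L$. We use it to identify
\[
\cF=\{N\in\cM\mid N(\cT_{\geq1})=0\}.
\]
Let $\cH\subseteq\ho(\cS)$ be the full subcategory of objects isomorphic to a distinguished triangle $C$ with $M(C)\in\cF$. By Proposition~\ref{prop:lifting}, we may and will represent them by distinguished triangles with $X,Y,Z\in\cT_{\geq0}$. Then $C_p\in\cT_{\geq1}$ for all $p<0$.

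\begin{lemma}\label{lem:hom}
For $C,C'\in\cH$ and $i<0$ we have $\Hom(C,C'[i])=0$ in $\ho(\cS)$. The functor $M$ induces an equivalence $\cH\simeq\cF$.
\end{lemma}
\begin{proof}
Let $E$ be the complex of all graded maps, periodic or not, so that $E^i=\prod_p\Hom(C_p,C'_{p-i})$. It has the automorphism $(tf)_p=\Sigma f_{p+3}$. The map $1-t$ is surjective in each degree, as one sees by solving $(1-t)f=g$ recursively in both directions. Its kernel $E_{\mathrm{per}}$ computes the groups $\Hom(C,C'[i])$.

Put $N=M(C')$. Since $\ol C$ and $\ol{C'}$ are complete resolutions, $H^i(E)$ is the Tate cohomology of $M(C)$ with coefficients in $N$. This is the cohomology of the complex which has $N(C_i)$ in degree $i$. That complex vanishes in negative degrees, and its $H^0$ is $\Hom(M(C),N)$. The exact sequences
\[
H^{i-1}(E)\to H^i(E_{\mathrm{per}})\to H^i(E)
\]
now give the vanishing, and show that $M$ is well defined and faithful on $\cH$. It is full by Proposition~\ref{prop:lifting} and essentially surjective by definition.
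\end{proof}

\begin{prop}\label{prop:tstructure}
The extension closure of $\cH$ is the heart of a bounded t-structure on $\cS$.
\end{prop}
\begin{proof}
We first show that $\cH$ generates $\ho(\cS)$ as a triangulated category. Let $\cG\subseteq\md(\cT)$ consist of the functors $M(C)$, where $C$ is distinguished and lies in the triangulated hull of $\cH$. It contains $\cF$ and the representable functors $\ol U=M(D_0U)$. By Proposition~\ref{prop:lifting}, if two terms of a short exact sequence lie in $\cG$, then so does the third.

Let $N\in\cM$. Its restriction to $\cT_{\geq1}$ has a finite resolution by representable functors, and we prove $N\in\cG$ by induction on the number of terms. If there are none, then $N\in\cF$. Otherwise, the zeroth term gives a morphism $\ol P\to N$ with $P\in\cT_{\geq1}$. Its kernel and cokernel lie in $\cM$. The kernel lies in $\cG$ by induction, hence so does the image. The cokernel vanishes on $\cT_{\geq1}$, so it lies in $\cF$. Thus $N\in\cG$.

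By Proposition~\ref{prop:lifting}, the hull of $\cH$ therefore contains all distinguished triangles with terms in $\cT_{\geq0}$. If $C$ is any distinguished triangle, then $C[3m]$ is of this kind for $m\gg0$. Every object of $\Delta(\cT)$ is an iterated extension of distinguished triangles, so $\cH$ generates.

Next, Proposition~\ref{prop:lifting} lifts each short exact sequence in $\cF$ to an exact triangle
\begin{equation}\label{eq:lifted}
C'\to C\to C''\to C'[1]
\end{equation}
with $C',C,C''\in\cH$ and the given first map. By Lemma~\ref{lem:hom}, the second map is a cokernel of the first in $\cH\simeq\cF$, so it is the given one up to isomorphism. Hence the cone of a monomorphism of $\cH$ lies in $\cH$, and the cone of an epimorphism lies in $\cH[1]$. By the octahedral axiom, the cone of any morphism of $\cH$ lies in $\cH[1]*\cH$, where $*$ denotes the class of extensions. Together with the vanishing in Lemma~\ref{lem:hom}, this gives
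\[
\cH[a]*\cH[b]\subseteq\cH[b]*\cH[a]\qquad\text{for }a<b.
\]
The operation $*$ is associative, so every object of $\cS$ lies in some $\cH[a_1]*\dots*\cH[a_s]$ with $a_1\geq\dots\geq a_s$. The extension closures of $\bigcup_{a\geq0}\cH[a]$ and $\bigcup_{a<0}\cH[a]$ are orthogonal by Lemma~\ref{lem:hom}. They therefore form a bounded t-structure with the stated heart.
\end{proof}

For $C\in\Delta(\cT)$, the complex $v(C)=(v(C_p))_{p\in\Z}$ is bounded. The functor $C\mapsto v(C)$ is exact and sends $\cP$ to contractible complexes. By the universal property of the stable hull, it induces an exact functor
\[
\Psi\colon\cS\to D^b(\cV).
\]
Write $D^b_\cF(\cV)$ for the full subcategory of complexes with homology in $\cF$. By Barwick's theorem, its $K$-theory is $K(\cF)$.

\begin{prop}\label{prop:psi}
There is a natural isomorphism $\Psi(C)\cong M(C)$ for $C\in\cH$. The functor $\Psi$ takes values in $D^b_\cF(\cV)$ and induces an equivalence $K(\cS)\simeq K(\cF)$.
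\end{prop}
\begin{proof}
Let $C\in\cH$. Then $v(C_p)=0$ for $p<0$. For $W\in\cT_{\geq1}$, applying $\Hom(W,-)$ to the bounded complex $(\tau_{\geq1}C_p)_{p\geq0}$ gives a resolution of $M(C)(W)=0$. So this complex in $\cT_{\geq1}$ is contractible. By \eqref{eq:v}, the complex $v(C)$ is quasi-isomorphic to the restriction of $(\ol C_p)_{p\geq0}$ to $\cT_{\geq0}$, and hence to $M(C)$.

By Proposition~\ref{prop:tstructure}, it follows that $\Psi$ is a t-exact functor $\cS\to D^b_\cF(\cV)$. The exact functor $\cS^\heartsuit\to\cF$ is an equivalence on $\cH$. It kills no nonzero object, so it is faithful.

Let $B\subseteq C$ be a subobject in $\cS^\heartsuit$ of an object of $\cH$. Lift $\Psi B\to\Psi C\to\Psi C/\Psi B$ to a triangle \eqref{eq:lifted}. The composite $B\to C''$ vanishes by faithfulness, so $B\subseteq C'$. Since $\Psi(C'/B)=0$, we get $B=C'$. Thus $\cH$ is closed under subobjects and quotients in $\cS^\heartsuit$. D\'evissage and Barwick's theorem give $K(\cH)\simeq K(\cS^\heartsuit)\simeq K(\cS)$, and the claim follows from $\cH\simeq\cF$.
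\end{proof}

\begin{notation}\label{not:reduced}
Let $\sigma\colon\cT^\oplus\times\cT^\oplus\to\Delta(\cT)$ send $(X,Z)$ to the split triangle $D_2X\oplus D_1Z$, so that $(x,z)\sigma=\id$. We write $R_n(\cT)$ for the cokernel of $\sigma$ on $K_n$. The map $x-y+z$ vanishes on the image of $\sigma$ and induces a map $\chi\colon R_n(\cT)\to K_n(\cT^\oplus)$.
\end{notation}

\begin{corollary}\label{cor:diagram}
For every $n$, there is a commutative diagram with exact rows
\[
\begin{tikzcd}
0\ar[r]&K_n(\cT^\oplus)\ar[r,"D_0"]\ar[d,equal]&R_n(\cT)\ar[r,"\Psi"]\ar[d,"\chi"]&K_n(\cF)\ar[r]\ar[d,"j"]&0\\
0\ar[r]&K_n(\cT^\oplus)\ar[r,"1+\Sigma^{-1}"]&K_n(\cT^\oplus)\ar[r,"e"]&K_n(\cV)\ar[r]&0.
\end{tikzcd}
\]
\end{corollary}
\begin{proof}
The bottom row is Proposition~\ref{prop:euler}. The triangle $D_0U$ has terms $(\Sigma^{-1}U,0,U)$, so the left square commutes. In particular, $D_0$ is injective. By Proposition~\ref{prop:contractible} and the injectivity of $\sigma$, the map $K_n(\cP)\to K_n(\Delta(\cT))$ is then injective for all $n$. Exactness of the top row follows from \eqref{eq:frobenius} and Proposition~\ref{prop:psi}.

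Every class in $K_n(\Delta(\cT))$ comes from the triangles with terms in some $\cT_{\geq-m}\cap\cT_{\leq m}$. For these, the complexes $v(C)$ lie in a fixed finite range of degrees. By additivity, $j\Psi$ is the alternating sum of the maps induced by $C\mapsto v(C_p)$. Since $C_{p+3\ell}=\Sigma^{-\ell}C_p$, this sum is $e\chi$.
\end{proof}

\section{The $K$-theory spectrum}

\begin{definition}\label{def:K}
For a triangulated category $\cT$, let $\KK(\cT)$ be the cofiber of the map of spectra $(x,y,z)\colon K(\Delta(\cT))\to K(\cT^\oplus)^3$.
\end{definition}

A triangle functor preserves distinguished triangles and termwise split sequences. So it induces an exact functor on $\Delta$ which commutes with $x$, $y$ and $z$. Isomorphisms of triangle functors induce isomorphisms of these functors. Hence $\KK$ is a functor on the $(2,1)$-category of triangulated categories.

\subsection{The spectrum of an exact \texorpdfstring{$\infty$}{infinity}-category}
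Let $\cE$ be an exact $\infty$-category in which $g$ is a fibration whenever some composite $gf$ is one. Abelian categories and stable $\infty$-categories have this property.

Write $\Ch(\cE)$ for the $\infty$-category of diagrams $X\to Y\to Z$ with a nullhomotopy of the composite, equipped with the termwise exact structure. By additivity, $K(\Ch(\cE))\simeq K(\cE)^3$. The exact sequences of $\cE$ span full subcategories
\[
\Delta(\cE)\subseteq\Ch(\cE^\oplus)\qquad\text{and}\qquad S_2(\cE)\subseteq\Ch(\cE).
\]
Both are closed under extensions, since by Proposition~\ref{prop:klemenc} they are cut out by the vanishing of the total cofiber $\Tot$ in $\sh(\cE)$. We define $\KK(\cE)$, $R_n(\cE)$ and $\chi$ by the formulas of Definition~\ref{def:K} and Notation~\ref{not:reduced}.

\begin{lemma}\label{lem:conflations}
The map $(x,z,\Tot)\colon K(\Delta(\cE))\to K(\cE^\oplus)^2\times K(\Ac(\cE))$ is an equivalence. In particular, $\Tot$ induces an isomorphism $R_n(\cE)\cong K_n(\eff(\cE))$.
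\end{lemma}
\begin{proof}
Let $\cB_0\subseteq\Ch(\Kb(\cE))$ be the extension-closed subcategory of complexes $Y\to Z\to N$ with $Y,Z\in\cE$ and $N\in\eff(\cE)$. As $N$ lies in degree zero, such a complex amounts to a morphism $Y\to Z$ together with a map $\coker(\ol Y\to\ol Z)\to N$. By additivity,
\[
K(\cB_0)\simeq K(\cE^\oplus)^2\times K(\eff(\cE)).
\]
Let $\cB_1$ and $\cB_2$ be the full subcategories where this map is an epimorphism and an isomorphism, respectively. The long exact homology sequence of the complexes $\ol Y\to\ol Z\to N$ shows that $\cB_{i+1}$ is closed under extensions and admissible quotients in $\cB_i$. An object $(Y,Z,N)$ of $\cB_0$ embeds into $(Y,Z\oplus Z',N)\in\cB_1$ with quotient $(0,Z',0)$, where $\ol{Z'}\to N$ is an epimorphism. An object of $\cB_1$ embeds into $(Y\oplus Y',Z,N)\in\cB_2$ with quotient $(Y',0,0)$, where $\ol{Y'}$ covers the finitely generated functor $\ker(\ol Z\to N)$. By resolution, $K(\cB_2)\simeq K(\cB_0)$.

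Let $(Y,Z,N)\in\cB_2$, and present $N$ by a fibration $Y_1\to Z_1$. Lift $\ol Z\to N$ to a morphism $Z\to Z_1$. The pullback $Y_1\times_{Z_1}Z\to Z$ is a fibration which vanishes in $N$, so it factors through $Y$. By our assumption on $\cE$, the morphism $Y\to Z$ is a fibration. Proposition~\ref{prop:klemenc} now shows that the autoequivalence
\[
(X\to Y\to Z)\longmapsto(Y\to Z\to\Tot)
\]
of $\Ch(\Kb(\cE))$ restricts to an equivalence of exact $\infty$-categories $\Delta(\cE)\simeq\cB_2$. Since $K(\eff(\cE))\simeq K(\Ac(\cE))$ by Barwick's theorem, $(y,z,\Tot)$ is an equivalence. The image of $\Tot$ in $K_*(\cE^\oplus)$ is $x-y+z$, so we may replace $y$ by $x$.
\end{proof}

\begin{prop}\label{prop:exact}
There is a natural equivalence $\KK(\cE)\simeq K(\cE)$.
\end{prop}
\begin{proof}
Consider the squares
\[
\begin{tikzcd}[column sep=small]
\Delta(\cE)\ar[r]\ar[d]&\Ch(\cE^\oplus)\ar[d]\\
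S_2(\cE)\ar[r]&\Ch(\cE),
\end{tikzcd}
\quad
\begin{tikzcd}[column sep=small]
(\cE^\oplus)^2\ar[r,equal]\ar[d]&(\cE^\oplus)^2\ar[d]\\
\cE^2\ar[r,equal]&\cE^2,
\end{tikzcd}
\quad
\begin{tikzcd}[column sep=small]
\Ac(\cE)\ar[r]\ar[d]&\Kb(\cE)\ar[d]\\
0\ar[r]&\sh(\cE).
\end{tikzcd}
\]
The functors $(x,z)$ and $\Tot$ map the first square to the product of the other two. After applying $K$, this is an equivalence at each corner: by Lemma~\ref{lem:conflations} at the top left, and by additivity and the Gillet--Waldhausen theorem elsewhere. The third square becomes cartesian by localization. Hence so does the first, and
\[
\KK(\cE)\simeq\cofib\bigl(K(S_2(\cE))\to K(\cE)^3\bigr).
\]
By additivity, the first factor $K(\cE)$ maps to this cofiber by an equivalence.
\end{proof}

\subsection{Properties of the $K$-theory spectrum}\label{sec:properties}
Let $\cA$ be the heart of a bounded t-structure on $\cT$. A short exact sequence in $\cA$ extends uniquely and functorially to a distinguished triangle \cite[Sec.~1.1]{BBD}. This gives an exact functor $\Delta(\cA)\to\Delta(\cT)$ which commutes with $x$, $y$, $z$ and $\sigma$, and hence a map $\KK(\cA)\to\KK(\cT)$.

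\begin{prop}\label{prop:heart}
The map $\KK(\cA)\to\KK(\cT)$ is an equivalence.
\end{prop}
\begin{proof}
We have to show that the left square below is cartesian.
\[
\begin{tikzcd}
K(\Delta(\cA))\ar[r]\ar[d]&K(\cA^\oplus)^3\ar[d]\\
K(\Delta(\cT))\ar[r]&K(\cT^\oplus)^3
\end{tikzcd}
\qquad
\begin{tikzcd}
R_n(\cA)\ar[r,"\chi"]\ar[d,"\alpha"]&K_n(\cA^\oplus)\ar[d,"\beta"]\\
R_n(\cT)\ar[r,"\chi"]&K_n(\cT^\oplus)
\end{tikzcd}
\]
It suffices to check that its vertical maps are injective on homotopy groups and that the induced maps between the cokernels are isomorphisms. In the coordinates $(x,z,x-y+z)$, each horizontal map is, on $\pi_n$, the direct sum of an identity and $\chi$. So we may check the same conditions for the right square.

The triangle $C$ of a short exact sequence $X\to Y\to Z$ in $\cA$ lies in $\cH$, because $\ol Z$ vanishes on $\cT_{\geq1}$. Moreover, $M(C)\in\cF$ is the image under $\pi_0^*$ of the corresponding effaceable functor on $\cA$. By Lemma~\ref{lem:conflations} and Proposition~\ref{prop:psi}, the composite $\Psi\alpha$ is therefore
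\[
R_n(\cA)\cong K_n(\eff(\cA))\xrightarrow{\pi_0^*}K_n(\cF).
\]
For $A\in\cA$ we have $v(A)=\pi_0^*\ol A$, and $v(\Sigma^{-\ell}A)=0$ for $\ell\neq0$. So the composite $e\beta$ is
\[
K_n(\cA^\oplus)=K_n(\md(\cA))\xrightarrow{\pi_0^*}K_n(\cV).
\]
Both composites are injective by Proposition~\ref{prop:auslander}. Hence $\alpha$ and $\beta$ are injective, and Corollary~\ref{cor:diagram} yields a diagram with exact rows
\[
\begin{tikzcd}
0\ar[r]&K_n(\cT^\oplus)\ar[r]\ar[d,equal]&\coker(\alpha)\ar[r]\ar[d,"\chi"]&\coker(\Psi\alpha)\ar[r]\ar[d,"j"]&0\\
0\ar[r]&K_n(\cT^\oplus)\ar[r]&\coker(\beta)\ar[r]&\coker(e\beta)\ar[r]&0.
\end{tikzcd}
\]
The right vertical map is an isomorphism by Proposition~\ref{prop:auslander}. Thus the middle one is an isomorphism too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Functoriality was noted after Definition~\ref{def:K}, and $\KK(\cT)$ is connective as a cofiber of connective spectra. The group $K_0(\Delta(\cT))$ is generated by distinguished triangles. So $(a,b,c)\mapsto a-b+c$ identifies $\pi_0\KK(\cT)$ with the quotient of $K_0(\cT^\oplus)$ by the classes $[X]-[Y]+[Z]$ of distinguished triangles. This proves \eqref{item:zero}. Statement \eqref{item:heart} is the combination of Propositions~\ref{prop:exact} and~\ref{prop:heart}.

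For a stable $\infty$-category $\cC$, passing from a cofiber sequence to its distinguished triangle is an exact functor $\Delta(\cC)\to\Delta(\ho(\cC))$. It is natural in $\cC$ and compatible with $x$, $y$ and $z$. By Proposition~\ref{prop:exact}, we obtain a natural map
\[
K(\cC)\simeq\KK(\cC)\to\KK(\ho(\cC)).
\]
If $\cC$ has a bounded t-structure, the composite of this map with $K(\cC^\heartsuit)\to K(\cC)$ is the equivalence of \eqref{item:heart}. Barwick's theorem then gives \eqref{item:models}.
\end{proof}

\appendix
\section*{Appendix. Diagram lemmas in triangulated categories}
\setcounter{section}{1}
\setcounter{definition}{0}
Two lemmas from Section~2 remain to be proved, and we keep the notation of that section. The first adapts Klemenc's argument for effaceable functors \cite[Sec.~2.1]{Kle22} so that it needs no model.

\begin{prop}\label{prop:wide}
The subcategory $\cM\subseteq\md(\cT)$ is closed under kernels and cokernels.
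\end{prop}
\begin{proof}
Call a morphism of $\cT_{\geq0}$ a fibration if its fiber lies in $\cT_{\geq0}$, that is, if it is an epimorphism on $\pi_0$. Homotopy pullbacks in $\cT$ are weak pullbacks and preserve fibers. So the homotopy pullback of a fibration along a morphism of $\cT_{\geq0}$ is a fibration.

Let $\varphi\colon N\to N'$ be a morphism between functors presented by fibrations $Y\to Z$ and $Y'\to Z'$, and lift it to $Z\to Z'$. Its cokernel is presented by the fibration $Y'\oplus Z\to Z'$.

Let $P\to Z$ be a homotopy pullback of $Y'\to Z'$ along $Z\to Z'$, and let $Q\to P$ be a homotopy pullback of $Y\to Z$ along $P\to Z$. A morphism $W\to Z$ vanishes in $N'(W)$ exactly when it lifts to $P$. So $\ker\varphi$ is the image of $\ol P\to N$. A morphism $W\to P$ vanishes in $N(W)$ exactly when it lifts to $Q$. So $\ker\varphi$ is presented by the fibration $Q\to P$.
\end{proof}

\begin{prop}\label{prop:lifting}
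Every object of $\md(\cT)$ is isomorphic to $M(C)$ for a distinguished triangle $C$. For distinguished triangles $C'$, $C$ and $C''$, the following statements hold:
\begin{enumerate}
\item Every morphism $M(C')\to M(C)$ is induced by a morphism $f\colon C'\to C$ whose mapping cone is distinguished.
\item If $M(C')\cong M(C)$, then $C'\cong C$ in $\ho(\cS)$.
\item For every exact sequence $0\to M(C')\to M(C)\to M(C'')\to0$, there is an exact triangle $C'\to C\to C''\to C'[1]$ in $\ho(\cS)$ whose first map is a lift as in (1).
\end{enumerate}
\end{prop}
\begin{proof}
The first assertion follows by completing a presentation to a triangle. For (1), lift the morphism to a commutative square between the presentations. By \cite[Th.~1.8]{Nee91}, the octahedral axiom allows one to complete any such square to a morphism of triangles with distinguished mapping cone.

Suppose that $M(f)$ is a monomorphism. Applying $M$ to the exact sequence
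\[
C'\to C\oplus\Cone(\id_{C'})\to\Cone(f)
\]
gives an exact sequence $0\to\ol U\to M(\Cone(f))\to\coker M(f)\to0$, where $\ol U=M(\Cone(\id_{C'}))$ is representable. It splits because $\ol U$ is injective.

If $M(f)$ is an isomorphism, then $\Cone(f)$ is thus a complete resolution of a projective object. The short exact sequences of cycles in degrees $0$, $1$ and $2$ split one after the other. Translating these splittings by $\Sigma$ gives a periodic contracting homotopy, which proves (2). In the situation of (3) we get $M(\Cone(f))\cong M(C''\oplus D_0U)$. By (2), it follows that $\Cone(f)\cong C''$ in $\ho(\cS)$.
\end{proof}

\end{document}
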